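\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\pl}{\mathrm{p}}
\DeclareMathOperator{\Spec}{Spec}
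\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}

\title[Borel Orbit Closures in Spherical Schubert Varieties]{Borel Orbit Closures in Spherical Schubert Varieties, Atom Decompositions of their Coordinate Rings, and Normality Consequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex spherical variety and $Y\subseteq X$ a Borel orbit closure that is multiplicity-free in the sense of Brion. For projective $X$ we determine the homogeneous coordinate ring of $Y$ as a module over the Borel subgroup. It has a Schubert filtration, and in each degree its character is a sum of distinct Demazure atoms, one for each extremal weight vector of $\C[X]$ that does not vanish on $Y$. For arbitrary $X$ we deduce that $Y$ is normal with rational singularities. In simply-laced type this applies to every Borel orbit closure in every Levi-spherical Schubert variety of any $G/P$, and in every spherical product of two flag varieties. This answers, over $\C$, a question of Achinger and Perrin. It also proves, for all such products, Polo's conjecture on tensor products of Demazure modules, which is false in general.
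\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\C$, with Borel subgroup $B$, maximal torus $T\subseteq B$ and Weyl group $W$. For $v\in W$ let $X(v)\subseteq G/B$ be the Schubert variety. For a dominant weight $\lambda$ let $V(\lambda)$ be the irreducible module, and $\cL_\lambda$ the line bundle on $G/B$ with space of sections $V(\lambda)^*$. A normal $G$-variety is \emph{spherical} if it has a dense $B$-orbit. It then has finitely many $B$-orbits.

Hodges and Lakshmibai \cite{HL1} decomposed the coordinate ring of a Grassmannian Schubert variety under a Levi subgroup $L$, and found families for which the action of $L$ is spherical. They raised two problems: to decide which Schubert varieties are spherical, and to find what sphericity implies about them. For Levi subgroups the first has been solved for Grassmannians \cite{HL2}, for full flag varieties \cite{CS,GHY}, and for $\GL_N/P$ \cite{Min}. This paper concerns the second. A spherical Schubert variety has finitely many orbits of a Borel subgroup of $L$, and their closures include all of its Schubert subvarieties. We ask for these closures what standard monomial theory provides for Schubert varieties: the module structure of the coordinate ring, normality, and vanishing of cohomology.

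Let $X$ be spherical and $Y\subseteq X$ a $B$-orbit closure. Applying minimal parabolic subgroups $P_\alpha$ one after another raises $Y$ to $GY$. Each step comes with a generically finite map $P_\alpha\times^B Y\to P_\alpha Y$, and $Y$ is \emph{multiplicity-free} if all such maps are birational (cf. Definition \ref{def:mf}). Brion \cite{Br} introduced this notion, together with a descending induction which shows that such a $Y$ has rational singularities when $X$ is homogeneous or toroidal; see \cite{La} for related results in positive characteristic. The induction gives no information along the $G$-orbits contained in $Y$, and behaviour along these orbits appears as a hypothesis in the recent criterion \cite[Lemma A.1]{GKLX}. Schubert varieties and products of flag varieties are usually not toroidal. Particular families have been treated one at a time, notably products of two cominuscule flag varieties \cite{AP} and certain nilpotent orbit closures \cite{BP}.

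Our description of the coordinate ring is as follows. Suppose that $X$ is projective and that $\cL$ is an ample $G$-linearized line bundle. Then $H^0(X,\cL)$ is a direct sum of distinct modules $V(\lambda)^*$. Let $\pl_{v,\lambda}$ be the extremal vector of weight $-v\lambda$ in the summand $V(\lambda)^*$, and put
\[
S_\lambda(Y):=\bigcup_{v\,:\ \pl_{v,\lambda}|_Y\neq0}X(v)\ \subseteq\ G/B .
\]
We write $\cA_\mu$ for the Demazure atom of a weight $\mu$ (cf. Section \ref{subsec:schubert}).

\begin{theorem}\label{thm:A}
Let $X$ be any spherical $G$-variety and $Y\subseteq X$ a multiplicity-free $B$-orbit closure. Then $Y$ is normal and has rational singularities; in particular it is Cohen--Macaulay. If $X$ is projective and $\cL$ is as above, then moreover:
\begin{enumerate}[label=(\alph*)]
\item For every globally generated line bundle $\cM$ on $X$, the map $H^0(X,\cM)\to H^0(Y,\cM)$ is surjective and $H^i(Y,\cM)=0$ for $i>0$.
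\item The $B$-module $H^0(Y,\cL)$ has a filtration whose successive quotients are the modules $H^0(S_\lambda(Y),\cL_\lambda)$, one for each summand $V(\lambda)^*$ of $H^0(X,\cL)$.
\item The character of $H^0(Y,\cL)^*$ is $\sum\cA_\mu$, summed over the distinct weights $\mu=v\lambda$ with $\pl_{v,\lambda}|_Y\neq0$.
\end{enumerate}
\end{theorem}

The proof has three steps. First we contract an affine $X$ to a horospherical variety, following Popov \cite{Po}. The support $Z$ of the limit of $Y$ is then read off from the extremal vectors, and it is seminormal. Next we show that the normalization of the total space of this degeneration is bijective over $Z$. Brion's induction reduces this to the $G$-orbits contained in $Z$. We handle those with a one-parameter subgroup that contracts the whole family onto a toric variety; this is the step that removes all hypotheses on $X$. Finally, seminormality forces the normalization to be an isomorphism and the limit to be reduced. The idea of comparing the special fibre of the normalized family with the reduced limit is due to Knutson \cite{Kn}; see also \cite{AK}.

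The second theorem shows that in simply-laced type the hypothesis on $Y$ is very often automatic.

\begin{theorem}\label{thm:B}
Let $G$ be simply-laced. In each of the following cases, every Borel orbit closure in $X$ is multiplicity-free, and so satisfies Theorem \ref{thm:A}.
\begin{enumerate}[label=(\roman*)]
\item $X$ is a Schubert variety in any $G/P$, and the acting group is a standard Levi subgroup $L$ for which $X$ is spherical.
\item $X=G/P_1\times G/P_2$ is spherical for $G$.
\item $X$ is the cotangent bundle of a cominuscule flag variety of $G$.
\item $X$ is a normal closure of a spherical nilpotent orbit of $G$.
\item $X$ is any spherical $G$-variety whose weight lattice $\Lambda$ has the property that $2\alpha\in\Lambda$ implies $\alpha\in\Lambda$, for every simple root $\alpha$.
\end{enumerate}
Case (i) holds for arbitrary $G$ if all roots of $L$ are long.
\end{theorem}

Achinger and Perrin \cite{AP} proved, in any characteristic, that the orbit closures in case (ii) are normal and Cohen--Macaulay when $P_1$ and $P_2$ are cominuscule, and they asked whether this assumption can be dropped. Over $\C$ it can. They also gave a non-normal orbit closure for $\mathrm{Sp}_6$, so a condition on root lengths is needed. Case (iii) includes the conormal varieties of Schubert varieties studied in \cite{LS}. Case (iv) extends the normality results of \cite{BP}, which concern nilpotent elements of height two, in type $A$ or of rank at most two.

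Case (ii) also bears on Polo's conjecture \cite{Pol} that a tensor product of two dual Demazure modules has a Schubert filtration. Hodges \cite{Ho} has recently disproved it. We show that it holds in simply-laced type whenever the two highest weights define a spherical product of flag varieties (cf. Corollary \ref{cor:polo}). As an illustration we obtain an explicit Pieri rule for key polynomials in every degree (cf. Corollary \ref{cor:pieri}). We do not treat positive characteristic, nor orbit closures that are not multiplicity-free.

Section 2 collects preliminaries. Section 3 proves Theorem \ref{thm:A}. Section 4 proves Theorem \ref{thm:B} and gives the applications.

\section{Preliminaries}
\numberwithin{equation}{subsection}

\subsection{Schubert varieties and their section modules}\label{subsec:schubert}
Let $U$ be the unipotent radical of $B$, let $w_0\in W$ be the longest element, and let $2\rho^\vee$ be the sum of the positive coroots. We view a section of $\cL_\lambda$ as a function $f$ on $G$ with $f(gtu)=\lambda(t)f(g)$. A $T$-weight vector in $V(\lambda)^*$ is nonzero at $vB$ exactly when it has weight $-v\lambda$.

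We use the following facts \cite[Chapters 2 and 3]{BK}. Schubert varieties are normal, and intersections of unions of Schubert varieties are reduced. If $S$ is such a union and $\lambda$ is dominant, then $V(\lambda)^*\to H^0(S,\cL_\lambda)$ is surjective and $H^i(S,\cL_\lambda)=0$ for $i>0$.

Let $\mathcal I_v\subseteq\cO_{X(v)}$ be the ideal of the boundary $\partial X(v)=\bigcup_{u<v}X(u)$, and put
\[
Q_v(\lambda):=H^0(X(v),\mathcal I_v\otimes\cL_\lambda).
\]
By the facts above, $\mathcal I_v\otimes\cL_\lambda$ has no higher cohomology, and $H^0(S,\cL_\lambda)$ is filtered by the $Q_v(\lambda)$ with $X(v)\subseteq S$. The module $Q_v(\lambda)$ is zero unless $v$ is the shortest element that takes $\lambda$ to $v\lambda$. In that case the character of its dual is the \emph{Demazure atom} $\cA_{v\lambda}$. A \emph{Schubert filtration} of a $B$-module is a filtration with successive quotients of the form $H^0(S,\cL_\lambda)$; see \cite{Pol,vdK}.

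\subsection{Spherical varieties and the weak order}\label{subsec:spherical}
For a $B$-orbit $O$ let $\Lambda(O)$ be the group of characters of $B$ that are trivial on the stabilizer of a point of $O$. These are the weights of the $B$-eigenfunctions on $O$, and each weight determines its eigenfunction up to a scalar. The \emph{weight lattice} of a spherical variety is the lattice of its open $B$-orbit. The following facts can be found in \cite{Ti}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Spherical varieties have rational singularities. A $G$-orbit closure in a spherical variety $X$ is spherical, in particular normal, and its weight lattice is saturated in that of $X$.
\item\label{F2} If $X$ is affine and spherical, then $\C[X]=\bigoplus_{\lambda\in\Gamma}R_\lambda$ with $R_\lambda\cong V(\lambda)^*$. The monoid $\Gamma$ is finitely generated and is saturated in the group it generates.
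\item\label{F3} (Local structure theorem \cite{BLV}.) Let $X$ be affine and spherical, and let $f$ be a $B$-eigenfunction on $X$. Let $P$ be the stabilizer of the line $\C f$, with unipotent radical $P_u$ and standard Levi subgroup $M$. There is a closed $M$-stable subvariety $\Sigma\subseteq X_f$, spherical for $M$, such that $P_u\times\Sigma\to X_f$ is an isomorphism.
\item\label{F4} A spherical variety is covered by $G$-stable open sets, each of which is open in a projective spherical variety. A projective spherical variety is the image, under a birational $G$-morphism, of a projective \emph{toroidal} one. Toroidal means that every $B$-stable prime divisor containing a $G$-orbit is $G$-stable.
\end{enumerate}

We replace $G$ by a finite cover whenever a line bundle has to be linearized.

Let $Y$ be a $B$-orbit closure in a spherical variety, and let $P_\alpha\supset B$ be the minimal parabolic subgroup of a simple root $\alpha$. We say that $\alpha$ \emph{raises} $Y$ if $P_\alpha Y\ne Y$. In this case $P_\alpha Y$ is a $B$-orbit closure of dimension $\dim Y+1$, and $P_\alpha\times^BY\to P_\alpha Y$ is proper and generically finite. Its degree is the \emph{degree} of this step. If no simple root raises $Y$, then $Y$ is $G$-stable.

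\begin{definition}[\cite{Br}]\label{def:mf}
The orbit closure $Y$ is \emph{multiplicity-free} if every step in every sequence of raisings that starts at $Y$ has degree one.
\end{definition}

This property depends only on the open $G$-orbit of $GY$. It passes from $Y$ to $P_\alpha Y$. It also passes to the preimage of $Y$ in a $G$-linearized line bundle, viewed as a $G\times\Gm$-variety.

\subsection{The horospherical contraction}\label{subsec:contraction}
Let $X$ be affine and spherical, with $R=\C[X]$ as in \ref{F2}. Let $\pl_{v,\lambda}\in R_\lambda$ be an extremal vector of weight $-v\lambda$. The $B$-eigenfunctions are the multiples of the $\pl_{w_0,\lambda}$, and the other extremal vectors are their translates. Hence $\pl_{v,\lambda}\pl_{v,\mu}$ is a nonzero multiple of $\pl_{v,\lambda+\mu}$.

Fix an integer $m\ge1$, put $h(\lambda)=m\langle\lambda,2\rho^\vee\rangle$, and let
\[
\cR:=\bigoplus_{\lambda\in\Gamma}\ \bigoplus_{n\ge h(\lambda)}R_\lambda t^n\ \subseteq\ R[t].
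\]
By \cite{Po}, this is a finitely generated algebra, and $\cR/t\cR=\gr R$ is isomorphic to the subalgebra $\bigoplus_{\lambda\in\Gamma}H^0(G/B,\cL_\lambda)$ of $\C[G]^U$. The group $G\times\Gm$ acts on $\Spec\cR$. The open set $t\neq0$ is $X\times\Gm$, and the special fibre $X_0=\Spec\gr R$ is spherical.

Evaluation at $1\in G$ embeds the toric variety $\Delta=\Spec\C[\Gamma]$ in $X_0$ as a $T$-stable set of $U$-fixed points, and $X_0=G\Delta$. Writing $e^\lambda$ for the monomials on $\Delta$, we have
\begin{equation}\label{eq:eval}
f(g\cdot x)=f(g)\,e^\lambda(x)\qquad(f\in R_\lambda,\ g\in G,\ x\in\Delta).
\end{equation}

For a $B$-orbit closure $Y\subseteq X$ with ideal $I$, let $\cY\subseteq\Spec\cR$ be the closure of $Y\times\Gm$, and let $\nu:\widetilde\cY\to\cY$ be its normalization. The special fibre of $\cY$ has coordinate ring $\gr\C[Y]=\gr R/\gr I$. We denote the underlying reduced variety by $Z$.

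The family for $m$ is obtained from the family for $m=1$ by extracting an $m$th root of $t$. Suppose that $m$ is divisible by the multiplicities of the divisor of $t$ on the normalized family for $m=1$. Then the special fibre of $\widetilde\cY$ is generically reduced, by Abhyankar's lemma. It is therefore reduced, being a principal divisor on a normal variety. There are finitely many $Y$, and \emph{we fix $m$ so that this holds for all of them}.

\section{Decomposition results}

In Sections \ref{subsec:faces}--\ref{subsec:reduced} the variety $X$ is affine, and the notation is that of Section \ref{subsec:contraction}.

\subsection{The faces attached to an orbit closure}\label{subsec:faces}
Here $Y$ is an arbitrary $B$-orbit closure. For $v\in W$ and $\lambda\in\Gamma$ put
\[
\Gamma_v:=\{\lambda\in\Gamma\mid \pl_{v,\lambda}|_Y\ne0\},\qquad S_\lambda:=\bigcup_{v\,:\ \lambda\in\Gamma_v}X(v).
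\]
Since $Y$ is irreducible, $\lambda+\mu$ lies in $\Gamma_v$ if and only if both $\lambda$ and $\mu$ do. Thus $\Gamma_v$ is a face of $\Gamma$, and $\Delta_v:=\Spec\C[\Gamma_v]$ is a normal closed subvariety of $\Delta$.

\begin{lemma}\label{lem:Z}
We have $\C[Z]=\bigoplus_{\lambda\in\Gamma}H^0(S_\lambda,\cL_\lambda)$. Moreover $X(v)\subseteq S_\lambda$ if and only if $\lambda\in\Gamma_v$. In particular $\Gamma_v\subseteq\Gamma_u$ whenever $u\le v$.
\end{lemma}
\begin{proof}
The $\Gamma$-grading defines a torus action on $X_0$ that commutes with $G$. This action preserves each of the finitely many $B$-orbits, so the ideal $J$ of $Z$ is a direct sum of subspaces $J_\lambda\subseteq R_\lambda$. By \eqref{eq:eval}, $J_\lambda$ consists of all sections of $\cL_\lambda$ that vanish on a certain subset of $G/B$. Hence it consists of all sections that vanish on its own zero locus $S$, which is a union of Schubert varieties. As $J_\lambda$ is $T$-stable, $vB\in S$ if and only if $\pl_{v,\lambda}\notin J_\lambda$.

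Now $\pl_{v,\lambda}\in J$ if and only if $\pl_{v,n\lambda}\in\gr I$ for some $n\geq1$. The weight $-vn\lambda$ does not occur in any $R_\mu$ with $h(\mu)<h(n\lambda)$. Since $I$ is $T$-stable, it follows that $\pl_{v,n\lambda}\in\gr I$ if and only if $\pl_{v,n\lambda}\in I$. This in turn holds if and only if $\lambda\notin\Gamma_v$. Therefore $S=S_\lambda$, and all the assertions follow.
\end{proof}

Let $E_v=\overline{BvB}\times^B\Delta_v$. This is a normal variety that is affine over $X(v)$ and proper over $X_0$. Let $Z_v$ be its image in $X_0$. The ring $\C[E_v]=\bigoplus_{\lambda\in\Gamma_v}H^0(X(v),\cL_\lambda)$ is a quotient of $\gr R$, so it equals $\C[Z_v]$. Thus $Z_v$ is normal, and $Z=\bigcup_vZ_v$ by Lemma \ref{lem:Z}.

List the elements of $W$ as $v_1,v_2,\dots$ in an order that refines the Bruhat order. Let $J^i\subseteq\C[Z]$ be the ideal of $Z_{v_1}\cup\dots\cup Z_{v_i}$, with $J^0=\C[Z]$. If $\lambda\in\Gamma_{v_i}$, then the union of the $X(v_j)$ with $j<i$ and $\lambda\in\Gamma_{v_j}$ meets $X(v_i)$ exactly in its boundary. By Section \ref{subsec:schubert}, restriction to $Z_{v_i}$ therefore gives
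\begin{equation}\label{eq:pieces}
J^{i-1}/J^i\ \cong\ M_{v_i},\qquad\text{where}\quad M_v:=\bigoplus_{\lambda\in\Gamma_v}Q_v(\lambda)=H^0(E_v,\mathcal I_v\cO_{E_v}).
\end{equation}

\begin{lemma}\label{lem:seminormal}
A finite bijective morphism $Z'\to Z$, with $Z'$ reduced, is an isomorphism.
\end{lemma}
\begin{proof}
View $\varphi\in\C[Z']$ as a function on the set $Z$, and suppose that it vanishes on $Z_{v_1},\dots,Z_{v_{i-1}}$. The reduced preimage of the normal variety $Z_{v_i}$ maps finitely and bijectively onto it, hence isomorphically. So $\varphi$ is regular on $Z_{v_i}$. The part of $E_{v_i}$ lying over $\partial X(v_i)$ maps into $\bigcup_{u<v_i}Z_u$, because $\Delta_{v_i}\subseteq\Delta_u$ for $u<v_i$. Thus the restriction of $\varphi$ to $Z_{v_i}$ lies in $M_{v_i}$. By \eqref{eq:pieces} we may subtract an element of $J^{i-1}$ so that $\varphi$ vanishes on $Z_{v_i}$ as well. By induction on $i$, we get $\varphi\in\C[Z]$.
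\end{proof}

\subsection{Roots of eigenfunctions}
Let $\widetilde Y$ be the normalization of $Y$.

\begin{lemma}\label{lem:roots}
Let $Y$ be multiplicity-free and let $\varphi\in\C[\widetilde Y]$ be a $B$-eigenfunction. Suppose that $\varphi^r=f|_Y\neq0$ for some $r\ge1$ and some $B$-eigenfunction $f$ on $X$. Then $\varphi$ is the restriction of a $B$-eigenfunction on $X$.
\end{lemma}
\begin{proof}
Let $\chi$ be the weight of $\varphi$. It is enough to find an eigenfunction $f'$ on $X$ of weight $\chi$. Indeed $f'^r$ is then proportional to $f$, so $f'|_Y$ is nonzero and is proportional to $\varphi$. We use descending induction on $\dim Y$.

\textbf{Case 1:} $Y$ is raised by a simple root $\alpha$ with $\langle\chi,\alpha^\vee\rangle=0$. Then $\chi$ extends to a character of $P_\alpha$, and $f$ is an eigenfunction of $P_\alpha$. The formula $\varphi_1[p,y]=\chi(p)^{-1}\varphi(y)$ defines a function of weight $\chi$ on $P_\alpha\times^B\widetilde Y$, and $\varphi_1^r$ is the pullback of $f$. The step has degree one, so $\varphi_1$ is a rational function on $P_\alpha Y$. It is integral over $\C[P_\alpha Y]$, hence regular on the normalization. Now apply the induction hypothesis to $P_\alpha Y$.

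\textbf{Case 2:} there is no such root. Then $Y$ is stable under the stabilizer $P$ of $\C f$. In the notation of \ref{F3} we have $Y_f=P_u\times\Sigma'$, where $\Sigma'\subseteq\Sigma$ is closed, irreducible and $M$-stable. By \ref{F1}, $\Sigma'$ is normal. So $\varphi$ is regular on $Y_f$ and comes from a highest weight vector of $\C[\Sigma']$. By complete reducibility this vector lifts to a highest weight vector of $\C[\Sigma]$. We obtain a $B$-eigenfunction $f'$ of weight $\chi$ on $X_f$. Since $f'^r$ is proportional to $f$ and $X$ is normal, $f'$ is regular on $X$.
\end{proof}

\subsection{Reducedness of the limit}\label{subsec:reduced}
The next lemma deals with the points that cannot be reached by raising.

\begin{lemma}\label{lem:open}
Let $Y$ be multiplicity-free, and let $O\subseteq Z$ be a $B$-orbit that is open in its $G$-orbit. Then $\nu$ is bijective over $O$.
\end{lemma}
\begin{proof}
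The $G$-orbit of $O$ contains a point $x\in\Delta$, and then $z=w_0x$ lies in $O$. It is enough to show that $\nu^{-1}(z)$ is a single point.

Let $\gamma$ be the one-parameter subgroup of $T\times\Gm$ that acts on $ft^n$ with weight $m\langle\mu,2\rho^\vee\rangle-n$ when $f$ has $T$-weight $\mu$. All weights of $\gamma$ on $\cR$ are nonpositive, and the weight zero part is spanned by the elements $\pl_{w_0,\lambda}t^{h(\lambda)}$. By \eqref{eq:eval}, all functions of negative weight vanish at $z$. Hence $\gamma$ fixes $z$, and so it fixes each point of the finite set $\nu^{-1}(z)$. These points are therefore separated by the weight zero part $A$ of $\C[\widetilde\cY]$. We show that $A\subseteq\C[\cY]$.

The domain $\C[\widetilde\cY]$ is integral over $\C[\cY]$, so it too has no positive weights. Root vectors of $U$ raise the weight of $\gamma$, and therefore they annihilate $A$. So $A$ is spanned by elements $\psi=\varphi t^n$, where $\varphi\in\C[\widetilde Y]$ is a $B$-eigenfunction of some weight $\chi$ and $n=m\langle\chi,2\rho^\vee\rangle$.

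Such a $\psi\ne0$ satisfies an integral equation over $\C[\cY]$ that is homogeneous for $T\times\Gm$ and has nonzero constant term. Let $r$ be its degree. The constant term has $\gamma$-weight zero and $T$-weight $r\chi$. It is therefore the image of $ft^{rn}$ for a $B$-eigenfunction $f$ on $X$ of weight $r\chi$. Then $\varphi^r$ and $f|_Y$ are proportional. By Lemma \ref{lem:roots}, $\varphi$ is the restriction of a multiple of some $\pl_{w_0,\lambda}$. Since $\chi=-w_0\lambda$, we have $n=h(\lambda)$. Thus $\psi\in\C[\cY]$.
\end{proof}

\begin{theorem}\label{thm:affine}
Let $X$ be affine and let $Y$ be multiplicity-free. Then $\cY$ and $Y$ are normal, and
\[
\gr\C[Y]=\C[Z]=\bigoplus_{\lambda\in\Gamma}H^0(S_\lambda,\cL_\lambda).
\]
\end{theorem}
\begin{proof}
We use descending induction on $\dim Y$. The main point is that $\nu$ is bijective over $Z$. Suppose that it is not, and let $O\subseteq Z$ be a $B$-orbit of largest dimension whose points have more than one preimage. By Lemma \ref{lem:open}, some simple root $\alpha$ raises $\overline O$. Put $P=P_\alpha$, and let $O^+$ be the open $B$-orbit of $PO$. If $\alpha$ did not raise $Y$, then $P$ would act on $\widetilde\cY$, and the points of $O^+$ would also have several preimages. So $\alpha$ raises $Y$.

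The variety $P\cY$ is the family attached to $PY$, and it is normal by induction. The map $P\times^B\widetilde\cY\to P\cY$ is proper and birational, so its fibre $F$ over a point $z\in O$ is connected. This fibre is finite over the closed set
\[
C=\{pB\mid p^{-1}z\in\cY\}\subseteq P/B\cong\PP^1,
\]
and its points over $pB$ correspond to those of $\nu^{-1}(p^{-1}z)$.

If $C$ is finite, then $F$ is a single point. If $C=\PP^1$, then $O^+\subseteq Z$, and by the choice of $O$ the map $F\to C$ is bijective over a dense open set. Then exactly one component of $F$ dominates $\PP^1$, and it maps bijectively onto $\PP^1$. Any other component would be an isolated point, which connectedness excludes. In both cases $\nu^{-1}(z)$ is a single point. This contradicts the choice of $O$.

The special fibre of $\widetilde\cY$ is reduced by the choice of $m$, and we have shown that it maps bijectively onto $Z$. By Lemma \ref{lem:seminormal} it is isomorphic to $Z$. Hence $\C[\widetilde\cY]=\C[\cY]+t\,\C[\widetilde\cY]$. The grading of $\C[\widetilde\cY]$ by degree in $t$ is bounded below, so the graded Nakayama lemma gives $\widetilde\cY=\cY$. Thus $\cY$ is normal, with special fibre $Z$, and its open subset $Y\times\Gm$ is normal too. The formula follows from Lemma \ref{lem:Z}.
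\end{proof}

\subsection{Cohomology of line bundles}
Let $X$ now be a spherical variety that is projective over an affine variety, and let $\cL$ be ample and $G$-linearized. Put $R=\bigoplus_{k\ge0}H^0(X,\cL^k)$. Then $X=\Proj R$, and $\Spec R$ is spherical for $G\times\Gm$. If $Y\subseteq X$ is multiplicity-free, so is the cone $\widehat Y\subseteq\Spec R$ over $Y$. We apply the preceding sections to $\widehat Y$. In this subsection ``degree'' refers to $k$, and $H^i_+$ denotes local cohomology with respect to the ideal of elements of positive degree.

\begin{proposition}\label{prop:vanishing}
Let $Y$ be multiplicity-free. Then $Y$ is normal. For all $k\ge0$ we have $H^0(Y,\cL^k)=\C[\widehat Y]_k$, and $H^i(Y,\cL^k)=0$ for $i>0$.
\end{proposition}
\begin{proof}
Normality follows from that of $\widehat Y$. For the rest we must show that $H^i_+(\C[\widehat Y])_k=0$ for $i\ge1$ and $k\ge0$.

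We first prove the same vanishing for each $M_v$. If $\Gamma_v$ has no element of positive degree, then $M_v$ is annihilated by all elements of positive degree, and the claim is clear. Otherwise put $D=\C[\Gamma_v]$. The relative spectrum of $\bigoplus_{k\ge0}\cO(k)$ over $\Proj D$ is a normal toric variety, proper and birational over $\Spec D$. As toric singularities are rational, $H^b_+(D)_k=0$ for all $b$ and all $k\ge0$.

The sheaf $\mathcal I_v\cO_{E_v}$ has no higher cohomology, by Section \ref{subsec:schubert}. So $H^*_+(M_v)$ is its cohomology with supports in $\overline{BvB}\times^BV(D_+)$. The projection $E_v\to X(v)$ gives a spectral sequence
\[
\bigoplus_\lambda H^a(X(v),\mathcal I_v\otimes\cL_\lambda)\otimes H^b_+(D)_\lambda\ \Longrightarrow\ H^{a+b}_+(M_v),
\]
where $\lambda$ runs over the group generated by $\Gamma_v$. The left side vanishes in nonnegative degrees, which proves the claim. By \eqref{eq:pieces}, $H^i_+(\C[Z])_k=0$ for $i\ge1$ and $k\ge0$.

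Let $\cY$ be the family attached to $\widehat Y$. By Theorem \ref{thm:affine} we have $\C[\cY]/t=\C[Z]$. So $t$ acts surjectively on $H^i_+(\C[\cY])_k$ for these $i$ and $k$. This module is finitely generated over $\C[\cY]_0$, so its grading by degree in $t$ is bounded below. Hence it is zero. Inverting $t$ gives the result.
\end{proof}

\subsection{Rational singularities and the main theorem}
The following lemma is Brion's \cite{Br}. We include the argument for completeness.

\begin{lemma}\label{lem:toroidal}
Let $X$ be projective and toroidal, and let $Y$ be multiplicity-free with $GY=X$. Then $Y$ has rational singularities.
\end{lemma}
\begin{proof}
We use descending induction on $\dim Y$; the case $Y=X$ is \ref{F1}. If $Y\neq X$, then $Y$ lies in a $B$-stable prime divisor that meets the open $G$-orbit. Hence $Y$ contains no $G$-orbit. It is normal by Proposition \ref{prop:vanishing}.

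Let $\pi:Y'\to Y$ be a $B$-equivariant resolution, and suppose that $N=R^i\pi_*\cO_{Y'}$ is nonzero for some $i>0$. A component $C$ of the support of $N$ is not $G$-stable, so it is raised by some $\alpha$. Put $P=P_\alpha$. The support of $N$ does not depend on the resolution, so it would be $P$-stable if $Y$ were. Thus $\alpha$ raises $Y$, and $P\times^BY'\to PY$ is a resolution. By induction it has no higher direct images of the structure sheaf.

This resolution factors through $q:P\times^BY\to PY$, whose fibres have dimension at most one. The Leray spectral sequence therefore gives $q_*(P\times^BN)=0$. But $PC$ is not contained in the support of $N$. So the support of $P\times^BN$ meets the fibre of $q$ over a general point of $PC$ in a nonempty finite set, and $q_*(P\times^BN)\ne0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By \ref{F4} we may assume throughout that $X$ is projective. Then $Y$ is normal by Proposition \ref{prop:vanishing}.

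(a) The total space of $\cM^{-1}$ is spherical for $G\times\Gm$, and it is projective over the affine variety $\Spec\bigoplus_{j\ge0}H^0(X,\cM^j)$. The preimage of $Y$ in it is multiplicity-free. Apply Proposition \ref{prop:vanishing} to this preimage, with $k=0$, and take the component $j=1$.

(b) By Proposition \ref{prop:vanishing}, $H^0(Y,\cL)=\C[\widehat Y]_1$. The filtration is the degree one part of the filtration in Theorem \ref{thm:affine}, refined according to $\lambda$.

(c) This follows from (b), Lemma \ref{lem:Z} and Section \ref{subsec:schubert}.

It remains to show that $Y$ has rational singularities. By \ref{F1} we may assume that $GY=X$. Choose $\pi:X'\to X$ birational, with $X'$ projective and toroidal, and let $Y'$ be the strict transform of $Y$. It is multiplicity-free, and it has rational singularities by Lemma \ref{lem:toroidal}. Part (a) for $X'$ gives $H^i(Y',\pi^*\cL^k)=0$ for all $i>0$ and all large $k$. Hence $R^i\pi_*\cO_{Y'}=0$ for $i>0$. As $Y$ is normal, it has rational singularities.
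\end{proof}

\begin{example}
Let $G=\mathrm{SL}_2$, $X=\PP^1\times\PP^1$ and $\cL=\cO(a,b)$ with $a\ge b\geq1$. Use coordinates $x_i,y_i$ on the factors, where the $x_i$ are $B$-eigenvectors, and put $\delta=x_1y_2-x_2y_1$. The summand $V(a+b-2j)^*$, for $0\le j\le b$, has extremal vectors $\delta^jx_1^{a-j}x_2^{b-j}$ and $\delta^jy_1^{a-j}y_2^{b-j}$. On $Y=\{x_2=0\}$ the second never vanishes, and the first vanishes unless $j=b$. So $H^0(Y,\cL)$ is filtered by $V(a-b)^*$ and $b$ one-dimensional modules. The total dimension is $a+1$, as it should be.
\end{example}

\begin{remark}
The hypothesis on $Y$ cannot be omitted. Let $X=\PP(\mathrm{Sym}^2\C^2)$, and let $Y$ be the $B$-stable tangent line of the invariant conic. It is raised by a step of degree two. For $\cL=\cO(k)$, the formula in Theorem \ref{thm:A}(c) would give dimension $\lfloor k/2\rfloor+1$ instead of $k+1$.
\end{remark}

\section{Consequences for spherical Schubert varieties}

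\subsection{Steps of degree two}
The first lemma is part of the rank one analysis of \cite{RS} and \cite{Br}.

\begin{lemma}\label{lem:two}
Suppose that $\alpha$ raises $Y$ with degree $d\ge2$, and let $O$ be the open $B$-orbit of $P_\alpha Y$. Then $d=2$, $2\alpha\in\Lambda(O)$ and $\alpha\notin\Lambda(O)$. Moreover $\langle\chi,\alpha^\vee\rangle$ is even for every $\chi\in\Lambda(O)$.
\end{lemma}
\begin{proof}
Let $x\in O$, and let $H$ be its stabilizer in $P_\alpha$. The map $pB\mapsto Bp^{-1}x$ matches the $H$-orbits in $P_\alpha/B\cong\PP^1$ with the $B$-orbits in $P_\alpha x$. The base point lies in the open $H$-orbit, and the open orbit of $Y$ corresponds to an $H$-orbit with $d$ points. So $d=2$, and the image of $H$ in $\mathrm{PGL}_2$ is the normalizer of a maximal torus.

The stabilizer $B_x=H\cap B$ then acts on $\PP^1$ through a group of order two. Its generator acts by $-1$ on the tangent line at the base point. Hence $\alpha(B_x)=\{\pm1\}$, which gives the two assertions about $\alpha$.

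Let $\varphi$ be an eigenfunction of weight $\chi$ on $O$. Then $p\mapsto\varphi(p^{-1}x)$ is an $H$-invariant rational section of a line bundle of degree $\langle\chi,\alpha^\vee\rangle$ on $\PP^1$. Its divisor is a multiple of the two-point orbit, so the degree is even.
\end{proof}

Let $\Phi=-\Phi$ be a set of characters of $T$. Call a $B$-variety $C$ a \emph{$\Phi$-cell} if there is a tower $C=C_n\to\dots\to C_0=\mathrm{pt}$ of $B$-equivariant $\mathbb A^1$-bundles in which each relative tangent bundle is a trivial bundle twisted by a character in $\Phi$.

Let $\Phi$ be the root system of $G$. Then every Schubert cell is a $\Phi$-cell, as one sees by filtering $U$ by normal subgroups of $B$ with one-dimensional quotients. Products of $\Phi$-cells are $\Phi$-cells. So is the restriction to a Schubert cell of a homogeneous vector bundle whose fibre has its weights in $\Phi$, by the Lie--Kolchin theorem.

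\begin{lemma}\label{lem:cell}
If $O$ is a $B$-orbit in a $\Phi$-cell, then $\Lambda(O)$ is generated by elements of $\Phi$.
\end{lemma}
\begin{proof}
We use induction on the length of the tower. Let $x\in O$, and let $H\subseteq B$ be the stabilizer of its image $x'\in C_{n-1}$. The group $H$ acts on the fibre $\mathbb A^1$ by affine maps, whose linear part is some $\beta\in\Phi$.

If the unipotent radical $H_u$ acts nontrivially, then it acts transitively. In this case $H=H_xH_u$, and so $\Lambda(O)=\Lambda(Bx')$. Otherwise $H$ acts through a diagonalizable group and has a fixed point. Then $H_x$ is $H$ or $H\cap\ker\beta$, and $\Lambda(O)$ is $\Lambda(Bx')$ or $\Lambda(Bx')+\mathbb Z\beta$.
\end{proof}

For case (v) we need a reduction to divisors, in the spirit of Brion's analysis of the weak order in simply-laced type \cite{Br}.

\begin{lemma}\label{lem:top}
Let $G$ be simply-laced. If a spherical $G$-variety has a step of degree two, then it has one that ends at a $G$-stable subvariety.
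\end{lemma}
\begin{proof}
Let $\alpha$ raise $Y$ with degree two, and choose $\dim Y$ as large as possible. Suppose that some $\beta$ raises $P_\alpha Y$. Let $Q$ be generated by $P_\alpha$ and $P_\beta$, let $x$ be a general point of $QY$, and put
\[
F=\{qB\in Q/B\mid q^{-1}x\in Y\}.
\]
Then $F$ has codimension at least two in $Q/B$, and the stabilizer $Q_x$ permutes its components transitively. Raising $Y$ corresponds to saturating $F$ by one of the two $\PP^1$-fibrations of $Q/B$. The degree of the step is the number of points of $F$ on a general fibre that meets $F$. By the choice of $Y$, in any sequence of raisings from $Y$ every step after the first has degree one.

\textbf{Case 1:} $F$ is finite. Along either reduced word of the longest element for $Q$, the product of the degrees is $|F|$. The word that starts with $\alpha$ gives $|F|=2$. The other word then shows that $\beta$ also raises $Y$ with degree two. So the two points of $F$ lie on a common fibre of both fibrations, which is impossible.\textbf{Case 2:} $F$ is a curve, and $Q/B$ is the variety of flags $(p,\ell)$ in $\PP^2$. Say that the fibration of $\alpha$ forgets $p$. Since $\beta$ raises $P_\alpha Y$ with degree one, the lines $\ell$ that occur in $F$ form a pencil, through some point $p_0$. Thus $F$ has degree two over this pencil, inside the blow-up of $\PP^2$ at $p_0$. The exceptional curve is $Q_x$-stable and has degree one over the pencil, so it is not a component of $F$. Therefore $F$ projects onto a plane curve of degree at least two. This means that $\beta$ raises $Y$ and that $\alpha$ raises $P_\beta Y$ with degree at least two, contrary to the choice of $Y$.
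\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\Phi$ be the root system of $G$. In cases (i)--(iv), every Borel orbit in $X$ is isomorphic to an orbit in a $\Phi$-cell for the Borel subgroup of the acting group. For (i), (ii) and (iii) this follows from the examples preceding Lemma \ref{lem:cell}; the variety in (iii) is spherical because the abelian nilradical is a spherical module for the Levi subgroup. For (iv), each nilpotent orbit is open in its Jacobson--Morozov resolution $G\times^P\mathfrak g_{\ge2}$.

Suppose that a simple root $\alpha$ of the acting group gives a step of degree greater than one, and let $O$ be as in Lemma \ref{lem:two}. By Lemma \ref{lem:cell}, $\Lambda(O)$ is generated by roots $\beta$. None of them is $\pm\alpha$, because $\alpha\notin\Lambda(O)$. As $\alpha$ is long, $|\langle\beta,\alpha^\vee\rangle|\le1$ for each of them. These integers are even, so they are all zero. This contradicts $2\alpha\in\Lambda(O)$. The argument used only that $\alpha$ is long, so it also proves the last sentence of the theorem.

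In case (v), suppose that there is a step of degree two. By Lemmas \ref{lem:top} and \ref{lem:two}, some $G$-orbit closure has a weight lattice that contains $2\alpha$ but not $\alpha$, for a simple root $\alpha$. By \ref{F1} the same is then true of $\Lambda$, contrary to the hypothesis.
\end{proof}

\begin{corollary}
Let $X(w)\subseteq G/P$ be a Schubert variety that is spherical for a standard Levi subgroup $L$, where $G$ is simply-laced or all roots of $L$ are long. Then every irreducible closed subvariety $Y\subseteq X(w)$ that is stable under $B\cap L$ is normal with rational singularities. For every ample line bundle on $X(w)$, the graded pieces of the homogeneous coordinate ring of $Y$ are given by Theorem \ref{thm:A}(b) and (c), applied to the group $L$.
\end{corollary}

In the Grassmannian, the $L$-summands that index this decomposition are those computed in \cite{HL1}.

\begin{corollary}
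In a cominuscule flag variety of simply-laced type, the conormal variety of every Schubert variety is normal and has rational singularities.
\end{corollary}
\begin{proof}
A conormal variety is closed, irreducible and $B$-stable in the cotangent bundle. Apply Theorem \ref{thm:B}(iii).
\end{proof}

\subsection{Tensor products of Demazure modules}
For a dominant weight $\lambda$, let $P_\lambda$ be the stabilizer of the highest weight line of $V(\lambda)$. The pairs $(\lambda,\mu)$ for which $G/P_\lambda\times G/P_\mu$ is spherical are listed in \cite{St}. For $\GL_n$ they include all pairs of rectangular partitions, and all pairs in which one partition is a single row.

\begin{corollary}\label{cor:polo}
Let $G$ be simply-laced, and suppose that $G/P_\lambda\times G/P_\mu$ is spherical. For all $u,v\in W$, the module
\[
H^0(X(u),\cL_\lambda)\otimes H^0(X(v),\cL_\mu)
\]
has a Schubert filtration. The product of the two Demazure characters is a sum of distinct Demazure atoms. The atom $\cA_\eta$ occurs if and only if a summand of $V(\lambda)^*\otimes V(\mu)^*$ has an extremal vector of weight $-\eta$ whose image in this module is nonzero.
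\end{corollary}
\begin{proof}
Apply Theorems \ref{thm:A} and \ref{thm:B}(ii) to the image of $X(u)\times X(v)$ in $G/P_\lambda\times G/P_\mu$.
\end{proof}

We make one case explicit. For $a\in\mathbb N^n$ let $\kappa_a$ be the key polynomial, that is, the Demazure character for $\GL_n$ with extremal weight $a$. For $c\ge1$ put $a^{[c]}=\{r\mid a_r\ge c\}$. For subsets $I$ and $J$ of $\{1,\dots,n\}$, write $I\le J$ if they have the same size and the increasing list of $I$ is entrywise at most that of $J$. Let $h_r$ denote the complete homogeneous symmetric polynomial. For $r=1$, the product below is expanded into key polynomials in \cite{AQ}.

\begin{corollary}\label{cor:pieri}
For $r\ge1$ and $1\le i\le n$ we have
\[
h_r(x_1,\dots,x_i)\,\kappa_a=\sum_b\cA_b .
\]
The sum is over the $b\in\mathbb N^n$ with $|b|=|a|+r$ such that, for every $c\ge1$, either $b^{[c]}\le a^{[c]}$, or $b^{[c]}\setminus\{j\}\le a^{[c]}$ for some $j\in b^{[c]}$ with $j\le i$.
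\end{corollary}
\begin{proof}
Write $a=u\lambda$ with $\lambda$ a partition. Take $X=\PP^{n-1}\times\GL_n/P_\lambda$, and let $Y$ be the product of $\PP^{i-1}$ and the Schubert variety of $u$. By the classical Pieri rule, the summands of $\mathrm{Sym}^r(\C^n)^*\otimes V(\lambda)^*$ are the $V(\sigma)^*$ for which $\sigma/\lambda$ is a horizontal strip of size $r$.

Let $b$ be a permutation of such a $\sigma$. Let $z_j$ be the coordinates on $\PP^{n-1}$ and $\pl_I$ the Pl\"ucker coordinates. The extremal vector of weight $-b$ is $\prod_cf_c$, where
\[
f_c=\pl_{b^{[c]}}\quad\text{if }|b^{[c]}|=|a^{[c]}|,\qquad\qquad
f_c=\sum_{j\in b^{[c]}}\pm z_j\,\pl_{b^{[c]}\setminus\{j\}}\quad\text{otherwise}.
\]
The second expression is a coordinate of the wedge product of the point with the subspace of dimension $|a^{[c]}|$. Indeed, this product is a $B$-eigenvector of the right weight when $b$ is weakly increasing, and the other cases are its translates.

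On $Y$ the coordinates $z_1,\dots,z_i$ are independent and the others vanish. A coordinate $\pl_I$ with $|I|=|a^{[c]}|$ is nonzero on $Y$ exactly when $I\le a^{[c]}$. So $\prod_cf_c$ is nonzero on $Y$ exactly under the stated conditions. Conversely, these conditions force the decreasing rearrangement of $b$ to differ from $\lambda$ by a horizontal strip. Now apply Corollary \ref{cor:polo}.
\end{proof}

\end{document}
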